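\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newtheorem{theostar}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\N}{\mathcal N}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathcal E}
\newcommand{\one}{\mathbf 1}

\title[Rank and volume]{Rank and volume of congruence hyperbolic 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a cocompact congruence lattice of covolume $v$ in $\SO(4,1)$ needs $v^{1-o(1)}$ generators, uniformly over all commensurability classes. We also prove that any graph carrying the fundamental group of a closed congruence hyperbolic $4$-manifold has length at least a constant times the volume. The linear upper bound on the topological complexity of these manifolds therefore has the right exponent already on the $1$-skeleton. The main ingredient is a local inequality between the size of a convex hull and the number of generators spent on it, which we combine with the isolation of the Laplace eigenvalue $2$.
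\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Rank and volume}
Let $X$ be a symmetric space of non-compact type and $\Gamma$ an irreducible lattice in its isometry group. Write $\rk(\Gamma)$ for the minimal number of generators of $\Gamma$. Gelander \cite{Gel} showed that $\rk(\Gamma)\le C_X\vol(\Gamma\bs X)$. Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR} proved that a closed arithmetic manifold $\Gamma\bs X$ has a simplicial model of size linear in its volume. They show that linearly many top-dimensional simplices are needed, and they raise the possibility of much cheaper CW-models. The first case of this problem is that of the $1$-cells: is the rank of a congruence lattice really as large as its covolume?

In higher rank it is not. The rank is sublinear along Benjamini--Schramm convergent sequences by Fr\k{a}czyk--Mellick--Wilkens \cite{FMW}, and at most logarithmic for non-uniform lattices by Lubotzky--Slutsky \cite{LS}; see \cite{ABFG} for cells of higher dimension. For hyperbolic $n$-manifolds with $n\ge3$ the first $L^2$-Betti number vanishes, so the usual source of linear lower bounds is missing. The first Betti number of congruence covers can grow like a power of the volume \cite{Xue}, but the exponent is less than one \cite{SX,ABB}. Geometric lower bounds come from carrier graphs \cite{White,Souto}. Most recently, Zevenbergen \cite{Zev} used the arithmetic Margulis lemma of \cite{FHR} to show that the rank bounds the degree of the trace field. We determine the exponent in dimension four.

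\begin{theostar}\label{thm-rank}
For every $\eps>0$ there is $c_\eps>0$ such that every cocompact congruence lattice $\Gamma$ in $\SO(4,1)$ satisfies
\[
\rk(\Gamma)\ge c_\eps\vol(\Gamma\bs\mathbb H^4)^{1-\eps}.
\]
\end{theostar}

The lattice may have torsion, and the constant does not depend on its commensurability class. With Gelander's upper bound we get $\log\rk(\Gamma)\sim\log\vol(\Gamma\bs\mathbb H^4)$. If $M$ is a closed congruence hyperbolic $4$-manifold, it follows that every CW-complex homotopy equivalent to $M$ has at least $c_\eps\vol(M)^{1-\eps}$ edges. Every Morse function on $M$ has at least as many critical points of index $1$, and of index $3$. The congruence hypothesis is necessary: the right-angled $120$-cell group is arithmetic and virtually fibers algebraically \cite{JNW}, so it has subgroups of bounded rank and arbitrarily large finite index.

If generators are weighted by their length, we get the sharp bound. A \emph{carrier graph} of $M$ is a finite connected graph with a piecewise smooth map to $M$ which is surjective on $\pi_1$.

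\begin{theostar}\label{thm-length}
There is $c>0$ such that every carrier graph of a closed congruence hyperbolic $4$-manifold $M$ has length at least $c\vol(M)$.
\end{theostar}

The $1$-skeleton of the complex built in \cite{FHR} gives a carrier graph of length $O(\vol(M))$, so it is optimal up to a constant factor.

\subsection{The role of the spectrum}
Put $\theta=2-\frac1{26}$, so that $\theta(3-\theta)>2$. Bergeron and Clozel \cite[Th\'eor\`eme 1.2 of the arXiv version]{BC} proved that the Laplacian on functions of any congruence hyperbolic $4$-manifold $M$ satisfies
\begin{equation}\label{eq-spec}
\operatorname{Spec}(M)\subset\{0,2\}\cup[\theta(3-\theta),+\infty).
\end{equation}
The eigenvalue $2$ does occur \cite{BLS}. Both theorems above follow from a statement with no arithmetic in it.

\begin{theostar}\label{thm-spec}
There is $\rho>0$ such that the conclusions of Theorems \ref{thm-rank} and \ref{thm-length} hold for all closed hyperbolic $4$-manifolds which satisfy \eqref{eq-spec} and have injectivity radius at least $\rho$.
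\end{theostar}

The proof has three steps. In Section \ref{sec-growth} we turn a generating set into a process which fills $M$ by adding centers of small triangles, with only $O(\rk\Gamma)$ other interventions. This uses short carrier graphs, as in White \cite{White} and Souto \cite{Souto}, and a shortening move due to Arzhantseva and Ol'shanskii \cite{AO}.

In Section \ref{sec-local} we show that such a process can fill a set of growth exponent less than $2$ only at a cost proportional to its size, up to boundary terms. Each center carries an $\ell^2$-cycle, obtained by following its ancestors. We pair these cycles with cocycles coming from functions on the sphere at infinity, which are square-summable below exponent $2$ as in Bourdon--Pajot \cite{BP}. L\"uck's determinant argument \cite{Luck} controls the truncation error.

If $2$ were not an eigenvalue, every set of small density would have exponent less than $2$ and the proof would end there. Neighborhoods of totally geodesic hypersurfaces have exponent exactly $2$. In Section \ref{sec-eigen} we use the isolation of the eigenvalue $2$ to cut a set of small density into pieces whose small subsets have exponent less than $2$. The cutting procedure is modelled on Kun's expander decomposition \cite{Kun}. In Section \ref{sec-proofs} we observe each piece at a time when it has just begun to be filled.

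\subsection*{Remarks}
We do not know how to remove the $\eps$ in Theorem \ref{thm-rank}, so we do not prove that the rank gradient of congruence towers is positive. The method also stops at dimension four; see Section \ref{sec-limits}. The theorem of Bergeron and Clozel rests on Arthur's endoscopic classification, whose last missing ingredient is supplied in \cite{HD}. Theorem \ref{thm-spec} does not depend on it.

\section{Preliminaries}

From now on $X=\mathbb H^4$. The letters $c,C$ denote positive absolute constants which may change from line to line, and $C(a)$ depends only on $a$.

\subsection{Gromov products}
Let $(p|q)_o=\frac12(d(o,p)+d(o,q)-d(p,q))$. This is $1$-Lipschitz in each variable, and $(p|q)_o+(o|q)_p=d(o,p)$. Since $X$ is CAT$(-1)$ it is strongly hyperbolic \cite{NS}, which means that
\begin{equation}\label{eq-strong}
e^{-(p|r)_o}\le e^{-(p|q)_o}+e^{-(q|r)_o}.
\end{equation}
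In particular
\begin{equation}\label{eq-hyp}
(p|r)_o\ge\min\{(p|q)_o,(q|r)_o\}-1.
\end{equation}
Triangles in $X$ are $1$-thin: two points of $[o,p]$ and $[o,q]$ at the same distance $t\le(p|q)_o$ from $o$ are at most $1$ apart. Hence each side of a triangle lies within distance $1$ of the union of the other two.

A sequence $p_0,\dots,p_k$ is \emph{straight} if $d(p_{i-1},p_i)\ge100$ and $(p_{i-1}|p_{i+1})_{p_i}\le3$ whenever these are defined.

\begin{lemma}\label{lem-straight}
In a straight sequence, $d(p_0,p_j)$ is strictly increasing and $(p_1|p_j)_{p_0}\ge96$ for all $j\ge1$.
\end{lemma}

\begin{proof}
We have $(p_0|p_{j+1})_{p_j}\le4$ by induction. Indeed the previous case gives $(p_0|p_{j-1})_{p_j}\ge96$, and we apply \eqref{eq-hyp}. So $d(p_0,p_{j+1})\ge d(p_0,p_j)+92$. The same bound for the reversed sequence reads $(p_j|p_0)_{p_1}\le4$, which gives the second claim.
\end{proof}

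\subsection{Nets}
Except in Section \ref{sec-cong}, $M=\Gamma\bs X$ is a closed manifold of injectivity radius at least $10$ satisfying \eqref{eq-spec}. Let $\N\subset X$ be the preimage of a maximal $1$-separated subset of $M$. For a $\Gamma$-invariant set $B\subset\N$ we write $|B|$ for its number of orbits, and sums over $B$ run over orbits unless we say otherwise. Put $V=|\N|$, so $V\asymp\vol(M)$. Fix $R=10^4$. Two points of $\N$ are \emph{neighbors} if their distance is at most $4R$. Let $D$ be an absolute bound for the number of neighbors of a point.

The \emph{legs} of a triple $p_1,p_2,p_3$ are the numbers $g_i=(p_j|p_k)_{p_i}$, where $\{i,j,k\}=\{1,2,3\}$. By thinness the triple has a \emph{center} $x\in\N$, that is, a point with
\begin{equation}\label{eq-center}
|d(x,p_i)-g_i|\le2\quad\text{and consequently}\quad(p_i|p_j)_x\le2\quad(i\ne j).
\end{equation}

\subsection{Counting pairs}\label{sec-pairs}
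For an invariant set $B\subset\N$ put
\[
P_r(B)=\sum_{x\in B}\#\{y\in B: d(x,y)\le r\},
\]
where the inner count takes place in $X$. Let $O_x$ be the open ball of radius $1/2$ about $x$. These balls are disjoint and have volume less than $1$. Let $\one_B\in L^2(M)$ be the indicator function of the image of $\bigcup_{x\in B}O_x$. Let $\Pi$ be the projection of $L^2(M)$ onto the sum of the eigenspaces for $0$ and $2$.

Convolution with a radial function $k$ acts on $\lambda$-eigenfunctions by the scalar $\int_Xk\varphi_\lambda$, where $\varphi_\lambda$ is the spherical function. Recall that $\varphi_\lambda>0$ for $\lambda\le9/4$. For such $\lambda$ and any $\lambda'>\lambda$ we have $|\varphi_{\lambda'}|<\varphi_\lambda$ away from the origin. Moreover $\varphi_0=1$ and $\varphi_{\theta(3-\theta)}(r)\le Ce^{(\theta-3)r}$.

\begin{lemma}\label{lem-pairs}
There is an absolute $C_0\ge1$ such that for all $r\ge0$
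\[
P_r(B)\le C_0e^{\theta r}|B|+C_0e^{3r}\|\Pi\one_B\|^2.
\]
\end{lemma}

\begin{proof}
Let $T$ be convolution with the indicator function of the ball of radius $r+1$. Then $P_r(B)\le C\langle T\one_B,\one_B\rangle$. The norm of $T$ is at most $Ce^{3r}$, and by \eqref{eq-spec} its norm on $\ker\Pi$ is at most $Ce^{\theta r}$.
\end{proof}

We call $B$ \emph{$L$-narrow} if $P_r(B)\le2C_0e^{\theta r}|B|$ for all $0\le r\le L$.

\subsection{Congruence lattices}\label{sec-cong}
As $\SO(4,1)$ is adjoint, an arithmetic lattice $\Gamma$ in it lies in a group $\SO(q,k)$ \cite[Proposition 1.2]{BoPr}. Here $k$ is a totally real field, and $q$ is a quadratic form of signature $(4,1)$ at one real place and definite at the others. It is a \emph{congruence} lattice if it contains a principal congruence subgroup.

\begin{proof}[Proof that Theorem \ref{thm-spec} implies Theorems \ref{thm-rank} and \ref{thm-length}]
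Let $\Gamma$ be a cocompact congruence lattice of covolume $v$. It preserves an $\mathfrak o_k$-lattice $\mathcal L\subset k^5$. Fix a prime $p>e^{2\rho}+1$, and let $\Gamma'$ be the kernel of the action of $\Gamma$ on $\mathcal L/p\mathcal L$. This is a congruence lattice, of index at most $p^{25[k:\mathbb Q]}$ in $\Gamma$.

Let $\gamma\ne1$ in $\Gamma'$ have translation length $\ell\ge0$. It is semisimple, and $(\gamma-1)/p$ is an integer matrix on the $\mathbb Z$-module $\mathcal L$. So this matrix has nonzero eigenvalues, and their product is a nonzero integer. They have modulus at most $2/p$, except for possibly one of modulus at most $(e^\ell+1)/p$. Hence $\ell>2\rho$, and Theorem \ref{thm-spec} applies to $\Gamma'\bs X$.

The preimage of a carrier graph in a finite cover is a carrier graph, which gives Theorem \ref{thm-length}. By \cite[Theorem 4]{FHR}, the $c[k:\mathbb Q]$-thin part of $\Gamma\bs X$ does not have full volume. So $v\ge ce^{c[k:\mathbb Q]}$, and the covolume $v'$ of $\Gamma'$ is at most $Cv^C$. Schreier's inequality gives
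\[
\rk(\Gamma)\ge\frac{\rk(\Gamma')}{[\Gamma:\Gamma']}\ge c_\eps\,v\,(v')^{-\eps},
\]
and Theorem \ref{thm-rank} follows since $\eps$ is arbitrary.
\end{proof}

\section{Growing a convex hull}\label{sec-growth}

\subsection{Constructions}
A \emph{$\Gamma$-graph} is a graph with a free action of $\Gamma$ and an equivariant map from its vertices to $\N$, such that adjacent vertices have images at distance at most $R$. The image of a vertex is its \emph{position}; many vertices may share one. Distances and Gromov products of vertices are those of their positions. We consider four \emph{moves}, each performed together with all its $\Gamma$-translates.
\begin{enumerate}
\item[(S)] Add an isolated vertex, called a \emph{seed}.
\item[(J)] Add an edge between two vertices at distance at most $R$.
\item[(E)] Add an edge between two vertices at distance at most $R$ which are already joined by a path of at most three edges.
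\item[(T)] Let $y_1,y_2,y_3$ lie on a path of at most three edges. Let $x\in\N$ satisfy $100\le d(x,y_i)\le R$ and $(y_i|y_j)_x\le2$ for $i\ne j$. Add a new vertex with position $x$ and join it to $y_1,y_2,y_3$, which are called its \emph{parents}.
\end{enumerate}
Moves (S) and (J) are \emph{paid}. A \emph{construction} is a finite sequence of moves starting from the empty graph. Its \emph{cost} is the number of paid moves, and its \emph{image} is the set of positions of its vertices. It is \emph{prepaid} if all paid moves come before all the others.

\begin{proposition}\label{prop-growth}
There is an absolute $c_0>0$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Some construction of cost at most $C\rk(\Gamma)$ has an image of at least $c_0V$ orbits.
\item If $M$ has a carrier graph of length $\ell$, then some prepaid construction of cost at most $C\ell$ has an image of at least $c_0V$ orbits.
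\end{enumerate}
\end{proposition}

\subsection{Saturated graphs}
A $\Gamma$-graph is \emph{saturated} if, whenever a move (E) or (T) is possible, the graph already contains an edge, respectively a vertex with three edges, of the kind that the move would add. A countable $\Gamma$-graph can be saturated by countably many moves (E) and (T). These do not merge or create connected components.

\begin{lemma}\label{lem-convex}
There is an absolute $\kappa$ such that, if $S$ is the set of positions of a component of a saturated $\Gamma$-graph, the convex hull of $S$ lies within distance $\kappa$ of $S$.
\end{lemma}

\begin{proof}
Join two vertices by a path $y_0,\dots,y_k$ with as few edges as possible and, subject to this, with $\sum\ell_i$ minimal, where $\ell_i=d(y_{i-1},y_i)$. By (E), vertices two or three steps apart on the path are at distance greater than $R$. Call step $i$ \emph{short} if $\ell_i<300$, and \emph{long} otherwise. A step adjacent to a short one has length greater than $R-300$. We claim that
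\begin{equation}\label{eq-turns}
(y_{i-1}|y_{i+1})_{y_i}<102,\qquad(y_{i-2}|y_{i+1})_{y_{i-1}}<402\ \text{ if step $i$ is short}.
\end{equation}

Let $g_-,g,g_+$ be the legs of $y_{i-1},y_i,y_{i+1}$. From $g_\pm+g\le R<g_-+g_+$ we get $g<g_\pm\le R-g$. If $g\ge102$, the center of the triple satisfies the conditions of (T) by \eqref{eq-center}. Replacing $y_i$ by the corresponding vertex shortens the path, which is impossible. Next let step $i$ be short, and let $g_-,g,g_+$ be the legs of $y_{i-2},y_{i-1},y_{i+1}$. Then $g-300<g_-\le R-g$ and $g<g_+\le R+300-g$. If $g\ge402$, the center again satisfies the conditions of (T), and we get a path with fewer edges. This proves \eqref{eq-turns}.

Put $G_i=(y_0|y_{i+1})_{y_i}$, so $G_0=0$. We show by induction that $G_i\le103$ if step $i$ is long and $G_i\le703$ if it is short. If step $i$ is long, then $(y_0|y_{i-1})_{y_i}=\ell_i-G_{i-1}\ge197$, so $G_i\le103$ by \eqref{eq-hyp} and \eqref{eq-turns}. If step $i$ is short and $i=1$, then $G_1\le\ell_1$. If it is short and $i\ge2$, then $(y_0|y_{i-2})_{y_{i-1}}>R-1003$. So $(y_0|y_{i+1})_{y_{i-1}}\le403$, and $G_i\le703$.

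Now $d(y_0,y_{i+1})-d(y_0,y_i)=\ell_{i+1}-2G_i$. A short step loses less than $300$, the step following it gains more than $8000$, and every other step gains at least $94$. Hence $d(y_0,y_k)\ge k-301$, and the same holds for subpaths. By the Morse lemma, $[y_0,y_k]$ lies within bounded distance of $S$. Finally, every point of the convex hull lies in a simplex with vertices in $S$, and so within bounded distance of an edge of that simplex.
\end{proof}

\subsection{Proof of Proposition \ref{prop-growth}}
It suffices to produce, with the stated paid moves, a saturated $\Gamma$-graph having a $\Gamma$-invariant component. The convex hull of its positions is then $X$, so they are $\kappa$-dense and form at least $c_0V$ orbits. Each move refers to finitely many earlier ones, so a finite subsequence of the moves yields all these orbits.

For (ii), note that $\ell\ge1$. Put a seed at each point of $\N$ within distance $1$ of the preimage of the carrier graph, and join any two seeds at distance at most $3$. This costs at most $C\ell$ and gives a connected graph, which we saturate.

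For (i), let $N=\rk(\Gamma)$. Among carrier graphs with first Betti number at most $N$, choose $\G$ with length within $1$ of the infimum. We may assume that its edges are geodesic and its vertices have valence at least $3$. It then has at most $2N$ vertices and $3N$ edges. Its $\Gamma$-cover $\tilde\G$ is connected and maps equivariantly to $X$. Near-minimality has the following consequence.
\begin{enumerate}
\item[$(*)$] Let $I=[a,m]$ be a subsegment of an edge of $\tilde\G$. If a path in $\tilde\G$ joins $a$ to a point $m'$ and avoids the interiors of all translates of $I$, then $d(m,m')\ge d(a,m)-1$.
\end{enumerate}
Indeed, delete the interior of $I$ from $\G$ and add the edge $[m',m]$. The new graph is connected and has the same Euler characteristic. It is a carrier graph, since $I$ is homotopic in $M$ to the given path followed by the new edge.

For each vertex of $\tilde\G$ put a seed within distance $1$ of it, and saturate. We now \emph{absorb} orbits of edges of $\tilde\G$ one at a time. At every stage, two vertices of $\tilde\G$ will have their seeds in the same component exactly when they are joined by a path of absorbed edges. Let $Y(a)$ be the closed convex hull of the positions of the component which contains the seed of $a$. Suppose that an unabsorbed edge $[a,b]$ has $d(Y(a),Y(b))\le300$. By Lemma \ref{lem-convex} we can connect the two components with a bounded number of paid moves. We do so, saturate, and declare the orbit of the edge absorbed. This stops after at most $3N$ rounds, at total cost at most $CN$.

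Let $\mathcal T$ be obtained from $\tilde\G$ by collapsing the absorbed edges. We show that $\mathcal T$ is a tree. This will finish the proof: $\Gamma$ acts freely on its edges and is one-ended, so it fixes a vertex, which corresponds to an invariant component.

Let $e=[a,b]$ be an oriented unabsorbed edge. Let $p=p(e)$ be its last point within distance $2$ of $Y(a)$, and let $m=m(e)$ be the point at distance $100$ further along. Let $H(e)$ be the closed half-space containing $b$ whose boundary is orthogonal to $e$ at $m$. Denote the reversed edge by $\bar e$. As $d(Y(a),Y(b))>300$, the points $p(e),m(e),m(\bar e),p(\bar e)$ are distinct and occur in this order. Therefore
\begin{equation}\label{eq-nested}
X\setminus H(\bar e)\subsetneq H(e).
\end{equation}

For $y\in Y(a)$ we have $(y|m)_p<5$. Otherwise the point of $e$ at distance $5$ after $p$ is within $1$ of the point of $[p,y]$ at distance $5$ from $p$. The latter is within $1$ of $Y(a)$, by thinness of the triangle formed by $p$, $y$ and the point of $Y(a)$ nearest to $p$. This contradicts the choice of $p$. For $o\in H(e)$ we have $(o|m)_p\ge99$, so \eqref{eq-hyp} gives $(y|o)_p<6$.

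Let $e'=[a',b']\ne e$ start at the same vertex of $\mathcal T$, with associated points $p',m'$. We claim that $H(e)\cap H(e')=\emptyset$. Suppose that $o$ lies in both. Since $Y(a')=Y(a)$, we get $d(p,p')=(p'|o)_p+(p|o)_{p'}<16$. Then $(o|m')_p\ge83$, so $(m|m')_p\ge82$ and $d(m,m')\le52$. The edge $e'$ is not a translate of $e$, as that translation would move $p$ by less than $16$. So $e'$ is a translate of $\bar e$ or lies over another edge of $\G$. In both cases the path from $a$ to $a'$ through absorbed edges, followed by $[a',m']$, avoids the interiors of all translates of $[a,m]$. By $(*)$ we get $d(m,m')\ge99$, a contradiction.

The claim and \eqref{eq-nested} give $H(e_{i+1})\subsetneq H(e_i)$ along any reduced edge path in $\mathcal T$. So $\mathcal T$ has no cycles. \qed

\section{The cost of narrow sets}\label{sec-local}

Fix a construction. Each move adds at most one orbit to the image. Let $Z(t)$ be the graph just after the move at which the $t$-th orbit appears, with $Z(0)=\emptyset$. Let $A(t)$ be its set of positions, so $|A(t)|=t$. For $s<t$ let $\nu(s,t)$ be the number of paid moves made in passing from $Z(s)$ to $Z(t)$. For $B\subset A(t)$ let $\partial_tB$ be the set of points of $B$ with a neighbor in $A(t)\setminus B$.

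\begin{proposition}\label{prop-local}
There are absolute constants $L\ge R$ and $c_1\in(0,1)$ with the following property. If $B_1,\dots,B_k$ are disjoint invariant $L$-narrow subsets of $A(t)\setminus A(s)$, then
\[
c_1\sum_i|B_i|\le\nu(s,t)+\sum_i|\partial_tB_i|.
\]
\end{proposition}

\begin{proof}
Put $b=\sum|B_i|$ and let $w$ be the right-hand side. The integer $L$ is chosen at the end. Call $x\in B_i$ \emph{good} if the first vertex with position $x$ was made by a move (T) and $d(x,\partial_tB_i)>L$. At least $b-C(L)w$ orbits are good.

\smallskip\noindent\emph{Step 1: flows.}
Let $x$ be good, and let $y_1,y_2$ be two parents of its first vertex. We grow a tree of ancestors, starting with the edges from that vertex to $y_1$ and $y_2$. Suppose that we have reached a vertex $y$ from $y'$. If $y$ is a seed, we stop. Otherwise \eqref{eq-hyp} shows that at least two parents $y''$ of $y$ satisfy $(y'|y'')_y\le3$, and we continue to two of them. The tree is finite because parents are older than their children.

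Every reduced path in the tree is straight, so by Lemma \ref{lem-straight} its vertices have distinct positions. Let $\phi^j_x$ be the unit flow which leaves the root towards $y_j$ and splits equally at each branching. Put $\phi_x=\phi_x^2-\phi_x^1$. This is a $1$-chain in $Z(t)$ whose boundary is supported on seeds, and the squares of its coefficients sum to at most $4$.

Since $\Gamma$ is residually finite, it has a normal subgroup $\Gamma'$ of finite index $n$ such that the positions of each tree, and all balls of radius $10L$, inject into $\Gamma'\bs X$. For the rest of this proof we work modulo $\Gamma'$, and sums over $x$ run over $\Gamma'$-orbits of good points.

\smallskip\noindent\emph{Step 2: the flows span few homology classes.}
For $B\subset\N$ let $\mathcal R(B)$ be the complex whose simplices are the sets of pairwise neighbors in $B$. Let $Y$ be the disjoint union of the finite complexes $\Gamma'\bs\mathcal R(B_i)$. We use real chains, with the simplices as an orthonormal basis. Define $\pi\colon C_1(\Gamma'\bs Z(t))\to C_1(Y)$ by sending an edge to the edge between the positions of its ends if this lies in $Y$, and to $0$ otherwise. Then $\|\pi\phi_x\|\le2$. We claim that there is a subspace $W$ such that
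\begin{equation}\label{eq-W}
\dim W\le Dnw,\qquad\pi\phi_x\in U:=\partial C_2(Y)+W\ \text{ for all good }x.
\end{equation}

To see this, follow the space of $1$-chains with boundary supported on seeds from $Z(s)$ to $Z(t)$. At the start $\pi$ vanishes on it, since the $B_i$ are disjoint from $A(s)$. A move (S) does not change it, and a move (J) raises its dimension by at most $n$. A move (E) or (T) enlarges it by the span of loops whose positions have diameter at most $4R$. Each such loop maps to a sum of boundaries of triangles of $\mathcal R(A(t))$. If a triangle does not lie in a single $B_i$, then any edge of it which lies in $B_i$ has both ends in $\partial_tB_i$. So we can take for $W$ the span of the edges with both ends in some $\partial_tB_i$ and of at most $n\nu(s,t)$ further chains. This proves \eqref{eq-W}.

\smallskip\noindent\emph{Step 3: approximate cocycles.}
For a good point $x\in B_i$ let $u_x(p)=e^{-(y_1|p)_x}$. By \eqref{eq-strong}, neighbors $p,q$ satisfy
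\begin{equation}\label{eq-decay}
|u_x(p)-u_x(q)|\le e^{-(p|q)_x}\le Ce^{-d(x,p)}.
\end{equation}
Let $\omega_x\in C_1(Y)$ have coefficient $u_x(q)-u_x(p)$ on each edge $[p,q]$ of $\mathcal R(B_i)$ with both ends within distance $L$ of $x$, and $0$ elsewhere.

The flow $\phi_x^j$ is an average of paths from the root to the leaves, and the distance to $x$ increases along each of them. The part of such a path within distance $L$ of $x$ is therefore an initial segment. It contains $y_j$, and it stays in $B_i$ because $x$ is good. Its last point $p$ satisfies $(y_j|p)_x\ge96$. So $u_x(p)\le e^{-96}$ if $j=1$, while $u_x(p)\ge e^{-2}-e^{-96}$ if $j=2$, by \eqref{eq-strong}. Telescoping gives $\langle\omega_x,\pi\phi_x\rangle\ge1/8$. Writing $\mathrm{pr}$ for orthogonal projections, we get from \eqref{eq-W} that
\begin{equation}\label{eq-lower}
\|\mathrm{pr}_U\,\omega_x\|\ge1/16.
\end{equation}

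The coboundary $\partial^*\omega_x$ is supported on triangles with vertices both inside and outside the ball of radius $L$ about $x$. By \eqref{eq-decay} and narrowness,
\begin{equation}\label{eq-defect}
\sum_x\|\partial^*\omega_x\|^2\le Ce^{-2L}\,n\sum_iP_L(B_i)\le Ce^{(\theta-2)L}nb.
\end{equation}
For an integer $L_0<L$ write $\omega_x=\omega_x'+\omega_x''$, where $\omega'_x$ is the part on edges with both ends within distance $L_0$ of $x$. In the same way,
\begin{equation}\label{eq-tail}
\sum_x\|\omega_x''\|^2\le Cn\sum_{r=L_0+1}^{L}e^{-2r}\sum_iP_r(B_i)\le Ce^{(\theta-2)L_0}nb.
\end{equation}
The matrix with columns $\omega_x'$ has entries bounded by $1$, and at most $C(L_0)$ nonzero entries in each row and column. So its operator norm is at most $C(L_0)$.

\smallskip\noindent\emph{Step 4: counting dimensions.}
The operator $\partial\partial^*$ on $C_1(Y)$, where $\partial\colon C_2(Y)\to C_1(Y)$, is a positive semidefinite integer matrix of size at most $Dnb$ and norm at most $3D$. The product of its nonzero eigenvalues is a positive integer. So for $0<\sigma<1$, at most $Cnb/\log(1/\sigma)$ of them lie in $(0,\sigma)$.

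Let $E\subset\partial C_2(Y)$ be the sum of the eigenspaces for eigenvalues at least $\sigma$, and let $E'$ be the orthogonal complement of $E$ in $U$. Then $\dim E'\le Dnw+Cnb/\log(1/\sigma)$, and
\[
\|\mathrm{pr}_U\,\omega_x\|^2\le\sigma^{-1}\|\partial^*\omega_x\|^2+2\|\omega_x''\|^2+2\|\mathrm{pr}_{E'}\,\omega_x'\|^2 .
\]
The last terms sum to at most $C(L_0)\dim E'$. We sum over $x$, divide by $n$, and use \eqref{eq-lower}, \eqref{eq-defect} and \eqref{eq-tail}:
\[
\frac{b-C(L)w}{256}\le\Big(Ce^{(\theta-2)L_0}+\frac{C(L_0)}{\log(1/\sigma)}+\frac{Ce^{(\theta-2)L}}{\sigma}\Big)b+C(L_0)w.
\]
As $\theta<2$, we can choose $L_0$, then $\sigma$, then $L$, so that the bracket is at most $1/512$.
\end{proof}

We now fix this $L$ and say \emph{narrow} for $L$-narrow. We put $\rho=10L$ and assume that $M$ has injectivity radius at least $\rho$. A single orbit is then narrow. All subsets of $\N$ below are $\Gamma$-invariant.

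\section{Decomposition of sets of small density}\label{sec-eigen}

Put $\eps_1=c_1/(4D)$. Given $S\subset A\subset\N$, let $\partial S$ be the set of points of $S$ with a neighbor in $A\setminus S$.

\begin{proposition}\label{prop-decomp}
For every $\eps>0$ there is $\delta\in(0,c_0)$ such that each nonempty $A\subset\N$ with $|A|\le\delta V$ satisfies one of the following.
\begin{enumerate}[label=(\roman*)]
\item There is a narrow set $B\subset A$ with $|A\setminus B|\le\eps_1|A|$.
\item There are disjoint sets $S_i\subset A$ and real numbers $0<n_i\le|S_i|$ with
\[
\Sigma:=\sum_in_i\ge\delta|A|,\qquad\sum_i|\partial S_i|\le\eps\Sigma.
\]
Moreover, for any choice of $B_i\subset S_i$ with $|B_i|\le\lceil n_i\rceil$, the $B_i$ which are not narrow have total size at most $\eps\Sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a smoothing operator.}
Let $K$ be convolution on $L^2(M)$ with a positive multiple of $e^{-4d}$, normalized so that its multiplier at the Laplace eigenvalue $2$ equals $1$. Let $k(p,q)$ be its kernel on $M$. By Section \ref{sec-pairs}, $K$ acts on constants by an absolute $\kappa_0>1$, and its norm on $\ker\Pi$ is at most an absolute $\kappa_1<1$. For every $j\ge1$ we have $\|\Pi\one_B\|^2\le\langle K^{2j}\one_B,\one_B\rangle$. So Lemma \ref{lem-pairs} gives an absolute $\eta\in(0,1)$ such that
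\begin{equation}\label{eq-crit}
\langle K^{2j}\one_B,\one_B\rangle\le\eta|B|\quad\Longrightarrow\quad B\text{ is narrow}.
\end{equation}

Let $\xi\in(0,1)$, to be chosen at the end in terms of $\eps$. For $B\subset A$, the projection of $\one_B$ to the constants has norm at most $\sqrt\delta\,\|\one_B\|$. Taking first $j$ large and then $\delta$ small, we arrange that $g_B=K^{2j}\one_B$ satisfies
\begin{equation}\label{eq-almost}
\|g_B\|\le2|B|^{1/2},\qquad\|Kg_B-g_B\|\le\xi|B|^{1/2}\qquad\text{for all }B\subset A.
\end{equation}
This is where we use that the eigenvalue $2$ is isolated on both sides. The shape of the kernel gives the Harnack inequality
\begin{equation}\label{eq-harnack}
g_B(p)\le e^{4d(p,q)}g_B(q),\qquad\text{whence}\qquad\sum_{x\in\N}g_B(x)^2\le C|B|.
\end{equation}
Put $f=g_A>0$ and define
\begin{align*}
\E(B)&=\frac12\iint k(p,q)f(p)f(q)\Big(\frac{g_B(p)}{f(p)}-\frac{g_B(q)}{f(q)}\Big)^2dp\,dq\\
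&=\langle g_B^2/f,\,Kf-f\rangle-\langle g_B,\,Kg_B-g_B\rangle .
\end{align*}
If the sets $B_i\subset A$ are disjoint, then $\sum g_{B_i}^2/f\le\sum g_{B_i}\le f$. So \eqref{eq-almost} gives
\begin{equation}\label{eq-energy}
\sum_i\E(B_i)\le4\xi|A|.
\end{equation}

\smallskip\noindent\emph{Step 2: the pieces.}
Let $\eta_1=e^{-2}\eta$. By \eqref{eq-crit} and \eqref{eq-harnack}, the set $\{x\in A:f(x)\le\eta_1\}$ is narrow. We assume that (i) fails, so $f>\eta_1$ on more than $\eps_1|A|$ orbits of $A$.

Let $\eps_2\in(0,\eps_1/2)$, to be chosen in terms of $\eps$. By \eqref{eq-harnack},
\[
\sum_{l\ge0}4^l\,|\{x\in A:f(x)>2^l\}|\le C|A|.
\]
So there is $\alpha\in[1,C(\eps_2)]$ such that $f>\alpha$ on at most $h|A|$ orbits of $A$, where $h=\eps_2/\alpha^2$. By the pigeonhole principle there is also $\beta\in[1/C(\eps_2),\eta_1]$ such that $\beta\le f<e^{16R}\beta$ on at most $h|A|$ orbits of $A$. These bounds do not depend on $\xi$. Put
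\[
A_1=\{x\in A:\beta\le f(x)\le\alpha\},\qquad\mu(S)=\sum_{x\in S}f(x)^2 .
\]
Then $\mu(A_1)\ge\eta_1^2\eps_1|A|/2$.

Let $e(S,S')$ be the number of orbits of pairs of neighbors in $S\times S'$. As long as $A_i\ne\emptyset$, choose $S_i$ with $\mu(S_i)$ minimal among the nonempty sets $S\subset A_i$ which satisfy $e(S,A_i\setminus S)\le h|S|$. The set $A_i$ is one of these. Put $A_{i+1}=A_i\setminus S_i$, and let $n_i=a\mu(S_i)/\alpha^2\le|S_i|$, where $a\in(0,1)$ is an absolute constant fixed in Step 3.

A point of $\partial S_i$ has a neighbor in another piece, or a neighbor in $A$ where $f>\alpha$, or a neighbor where $f<\beta$. In the last case $f<e^{16R}\beta$ at the point itself. Hence
\[
\sum_i|\partial S_i|\le(D+3)\frac{\eps_2|A|}{\alpha^2},\qquad\Sigma\ge\frac{a\eta_1^2\eps_1}{2}\cdot\frac{|A|}{\alpha^2}.
\]
We choose $\eps_2$ so that $\sum|\partial S_i|\le\eps\Sigma$. Decreasing $\delta$ if necessary, we also have $\Sigma\ge\delta|A|$.

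\smallskip\noindent\emph{Step 3: small subsets of pieces.}
Let $B\subset S_i$ with $2\le|B|\le\lceil n_i\rceil$, so that $|B|\le2n_i$. Let $F(x)$ be the mean of $g_B/f$ over $O_x$. By \eqref{eq-harnack} we have $F(x)f(x)\asymp g_B(x)$ and $\sum_{x}F(x)^2f(x)^2\le C|B|$. So for
\[
\tau=C\big(|B|/\mu(S_i)\big)^{1/2}\le C\sqrt a/\alpha
\]
with a large enough constant, the set $\{x\in A_i:F(x)>\tau\}$ has $\mu$-measure less than $\mu(S_i)$. By the choice of $S_i$, each subset $S$ of it satisfies $e(S,A_i\setminus S)\ge h|S|$.

Let $\psi=\max(F-\tau,0)$ on $A_i$. We apply the last inequality to the level sets of $\psi^2$. With sums over orbits of pairs of neighbors in $A_i$,
\[
h\|\psi\|^2\le\sum_{\{x,y\}}|\psi(x)^2-\psi(y)^2|\le\sqrt{2D}\,\|\psi\|\Big(\sum_{\{x,y\}}(F(x)-F(y))^2\Big)^{1/2}.
\]
On $O_x\times O_y$ we have $k(p,q)f(p)f(q)\ge c\beta^2$, so the last sum is at most $C\beta^{-2}\E(B)$. Thus $\|\psi\|^2\le C(\eps)\E(B)$, and
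\[
\langle g_B,\one_B\rangle\le C\alpha\sum_{x\in B}(\tau+\psi(x))\le C\sqrt a\,|B|+C(\eps)\big(|B|\,\E(B)\big)^{1/2}.
\]
Fix $a$ so that the first term is at most $\eta|B|/2$. By \eqref{eq-crit}, either $B$ is narrow or $|B|\le C(\eps)\E(B)$. Sets of at most one orbit are narrow. So by \eqref{eq-energy} the non-narrow $B_i$ have total size at most $C(\eps)\xi|A|$. This is at most $\eps\Sigma$ once $\xi$ is small.
\end{proof}

\section{Lower bounds for length and rank}\label{sec-proofs}

We prove Theorem \ref{thm-spec}. Consider a construction of cost $m\ge1$ whose image has at least $c_0V$ orbits. By Proposition \ref{prop-growth} it suffices to show that $m\ge cV$ if the construction is prepaid, and that in general
\begin{equation}\label{eq-goal}
m\ge\frac{V^{1-1/(J-1)}}{C(J)\log(2V)}\qquad\text{for every integer }J\ge2.
\end{equation}

We apply Proposition \ref{prop-decomp} to $A=A(T)$, where $T=\lfloor\delta V\rfloor$ and $\eps$ is specified below. We may assume that $T\ge1$, as otherwise $V$ is bounded. In case (i), Proposition \ref{prop-local} with $s=0$ and $t=T$ gives $c_1T/2\le m+D\eps_1T$. So $m\ge c_1T/4$ and we are done. We assume from now on that case (ii) holds. Note that for $s<t\le T$ the set $B=(S_i\cap A(t))\setminus A(s)$ satisfies
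\begin{equation}\label{eq-boundary}
|\partial_tB|\le|\partial S_i|+D\,|S_i\cap A(s)|.
\end{equation}

\subsection{Prepaid constructions}
Take $\eps=c_1/4$ and $s=m+1$. We may assume that $s<T$. The graph $Z(s)$ contains a vertex which is not a seed, so $\nu(s,t)=0$ for all $t>s$. Let $t_i$ be the first time at which $|S_i\cap A(t_i)|=\lceil n_i\rceil$, and put $B_i=(S_i\cap A(t_i))\setminus A(s)$. The narrow $B_i$ have total size at least $(1-\eps)\Sigma-s$. We apply Proposition \ref{prop-local} separately to each nonempty one, and sum using \eqref{eq-boundary}:
\[
c_1\big((1-\eps)\Sigma-s\big)\le\eps\Sigma+Ds.
\]
Hence $(D+1)s\ge c_1\Sigma/2\ge cV$, as required.

\subsection{General constructions}
Now paid moves occur throughout, and we must avoid charging one of them to many pieces. Put $Q=4D/c_1$, $\eps=c_1Q^{-J}/8$ and $\Lambda=T^{1/(J-1)}$. For $0\le j\le J$ let $t_{i,j}$ be the first time $t$ at which $|S_i\cap A(t)|\ge n_iQ^{j-J}$. The $J$ integers $a_{i,j}=t_{i,j+1}-t_{i,j}+1$, for $0\le j<J$, lie in $[1,T]$. So for each $i$ there is $j\in[1,J-1]$ with $a_{i,j-1}\le\Lambda a_{i,j}$.

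For this $j$, let $\ell_i$ be the largest power of $2$ not exceeding $a_{i,j}$. Choose a multiple $t_i$ of $\ell_i$ in $[t_{i,j},t_{i,j+1}]$, and put
\[
s_i=\max\{0,\ t_i-\lceil4\Lambda\rceil\ell_i\},\qquad B_i=(S_i\cap A(t_i))\setminus A(s_i).
\]
We have $t_i-t_{i,j-1}<a_{i,j}+a_{i,j-1}<4\Lambda\ell_i$, so $s_i<t_{i,j-1}$. Therefore
\[
|S_i\cap A(s_i)|<n_iQ^{j-1-J},\qquad\tfrac12n_iQ^{j-J}\le|B_i|\le\lceil n_i\rceil.
\]
In particular $|B_i|\ge Q^{-J}n_i$, and \eqref{eq-boundary} gives $|\partial_{t_i}B_i|\le|\partial S_i|+\frac{c_1}2|B_i|$.

Group the narrow $B_i$ according to the pair $(\ell_i,t_i)$, which determines $s_i$, and apply Proposition \ref{prop-local} once to each group. For a given $\ell$, a paid move is counted for at most $\lceil4\Lambda\rceil$ values of $t$. There are at most $1+\log_2T$ values of $\ell$. Summing over the groups we get
\[
\frac{c_1}2(Q^{-J}-\eps)\Sigma\le\frac{c_1}2\sum_{B_i\text{ narrow}}|B_i|\le\lceil4\Lambda\rceil(1+\log_2T)\,m+\eps\Sigma.
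\]
By the choice of $\eps$ this gives $\lceil4\Lambda\rceil(1+\log_2T)\,m\ge c_1Q^{-J}\Sigma/4$. As $\Sigma\ge\delta T$, we obtain \eqref{eq-goal}. This proves Theorem \ref{thm-spec}, and with it Theorems \ref{thm-rank} and \ref{thm-length}. \qed

\subsection{Limits of the method}\label{sec-limits}
The loss in Theorem \ref{thm-rank} comes only from the last grouping argument, which is needed because different pieces are filled at different times. If $M$ is as in Theorem \ref{thm-spec} and $2$ is not an eigenvalue, then Lemma \ref{lem-pairs} shows that every set of small enough density is narrow. In that case we get $\rk(\Gamma)\ge c\vol(M)$.

Propositions \ref{prop-growth} and \ref{prop-local} hold in $\mathbb H^n$ for every $n\ge4$, with the same proofs and any fixed exponent $\theta<2$. However, the tempered spectrum of $\mathbb H^n$ corresponds to the exponent $(n-1)/2$. For $n\ge5$, even the Ramanujan conjecture would not make Lemma \ref{lem-pairs} produce narrow sets.

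\end{document}
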